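\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{Salce's problem over finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\Mod}[1]{\hbox{\rm Mod-}{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\clS}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\card}[1]{\lvert{#1}\rvert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
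\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We construct a finite dimensional complex algebra such that the completeness of all cotorsion pairs in its module category implies the weak Vop\v{e}nka principle or, equivalently, that $\Ord$ is Woodin. If the principle fails, the algebra has a cotorsion pair whose left class is not precovering and whose right class is not preenveloping. This lower bound is optimal, so it gives the exact large cardinal strength of a positive answer to Salce's problem for arbitrary rings.
\end{abstract}

\maketitle

\section*{Introduction}

Cotorsion pairs go back to Salce~\cite{Sal}, who asked whether each of them is complete, that is, whether every module can be resolved by means of the two classes of the pair. Eklof and Trlifaj~\cite{ET} proved this for the pairs generated by a set, and their theorem was the basis of one of the proofs of the Flat Cover Conjecture~\cite{BEE}.

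For general pairs the answer depends on set theory. Eklof and Shelah~\cite{ES} forced a model in which $\mathbb{Q}$ has no precover by Whitehead groups. On the other hand, starting from a model of Vop\v{e}nka's principle, Cox~\cite{Cox} obtained one in which all cotorsion pairs over hereditary rings are complete. He left open the problem for arbitrary rings, and he asked, in the case of abelian groups, whether a positive answer needs large cardinals at all; see~\cite[Questions 5.2 and 5.3]{Cox}.

Our aim is to find out which large cardinals are needed for arbitrary rings. We prove in Theorem~\ref{thm:main} that there is a finite dimensional algebra of global dimension at most two over which the completeness of all cotorsion pairs implies the weak Vop\v{e}nka principle. By a theorem of Wilson~\cite{Wil}, this principle says that $\Ord$ is Woodin, so it yields in particular a proper class of strong cardinals. The converse implication is much easier. We include it in Corollary~\ref{cor:equiv} to show that no stronger axiom can be derived.

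The difficulty is that a class without approximations may acquire them when we pass to its double Ext-orthogonal class. Bazzoni and \v{S}\v{t}ov\'\i\v{c}ek~\cite{BS} showed that this happens to the flat Mittag-Leffler modules over a countable non-perfect ring. They consider a module built on a tree with $\lambda$ nodes and $2^\lambda$ branches, and compare the $2^\lambda$ maps from the nodes to a small module with the $2^{2^\lambda}$ choices available on the branches. We use the same count for the opposite purpose. It first gives us large modules which are Ext-orthogonal to all small modules in a class closed under transfinite extensions. It then forces any precover to receive a map which cannot exist.

\section{Preliminaries}

Rings are associative and unital, and modules are right modules. Following~\cite{Wil}, we work in G\"odel--Bernays set theory with the axiom of choice for sets. The results therefore also hold in ZFC for classes definable with parameters.

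For $\C \subseteq \Mod{R}$, we denote by $\C^\perp$ and ${^\perp\C}$ the right and the left orthogonal class with respect to $\Ext^1_R$. A \emph{cotorsion pair} is a pair $(\A,\B)$ with $\A = {^\perp\B}$ and $\B = \A^\perp$. It is \emph{complete} if each module is a quotient of a module from $\A$ by a submodule from $\B$. An \emph{$\A$-precover} of $N$ is a map $X \to N$ with $X \in \A$ through which every other such map factors, and $\A$ is \emph{precovering} if each module has one. Preenvelopes and preenveloping classes are defined dually. In a complete cotorsion pair, $\A$ is precovering and, by Salce's lemma~\cite{Sal,GT}, $\B$ is preenveloping.

A \emph{filtration} of $Z$ is a continuous increasing chain $(Z_\sigma \mid \sigma \le \tau)$ of submodules with $Z_0 = 0$ and $Z_\tau = Z$. We call $Z$ \emph{$\clS$-filtered} if it has a filtration whose factors $Z_{\sigma+1}/Z_\sigma$ are isomorphic to members of $\clS$. Given a filtration, the \emph{rank} $\rho(z)$ of $z \in Z$ is the least $\sigma$ with $z \in Z_\sigma$. It is a successor ordinal unless $z=0$.

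\begin{prop} \label{prop:ET} \cite[Lemma 1 and Theorem 2]{ET}
Let $\clS$ be a class of $R$-modules.
\begin{enumerate}
\item Every $\clS$-filtered module belongs to ${^\perp(\clS^\perp)}$.
\item Suppose that $R$ and all members of $\clS$ have cardinality at most $\kappa$, where $\kappa$ is infinite. Then each module $K$ with $\card{K} \le 2^\kappa$ is contained in a module $B \in \clS^\perp$ such that $B/K$ is $\clS$-filtered and $\card{B} \le 2^\kappa$.
\end{enumerate}
\end{prop}

The bound in (2) is read off from the construction. There are at most $2^\kappa$ isomorphism types in $\clS$, and $B$ is obtained in $\kappa^+$ steps, each of which attaches at most $(2^\kappa)^\kappa = 2^\kappa$ members of $\clS$.

The following obstruction to completeness is easy to move from one ring to another.

\begin{defn} \label{def:gap}
A \emph{gap} over $R$ consists of classes $\X,\Y \subseteq \Mod{R}$ with $\Ext^1_R(\X,\Y) = 0$ and of a module $N$ for which no homomorphism $\pi\colon X \to N$ has both of the following properties:
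\begin{enumerate}
\item[(i)] every map from a member of $\X$ to $N$ factors through $\pi$;
\item[(ii)] $\pi$ factors through every epimorphism $Z \to N$ with kernel in $\Y$.
\end{enumerate}
\end{defn}

\begin{lem} \label{lem:gap}
Let $(\X,\Y,N)$ be a gap, and put $\A = {^\perp\Y}$ and $\B = \A^\perp$. Then $\A$ is not precovering and $\B$ is not preenveloping.
\end{lem}

\begin{proof}
An $\A$-precover of $N$ would satisfy (i) and (ii). Next, let $K$ be the kernel of an epimorphism from a projective module onto $N$. If $K \to B$ is a $\B$-preenvelope, the pushout gives an exact sequence $0 \to B \to X \to N \to 0$. The map $X \to N$ satisfies (i), as $\Ext^1_R(\X,B) = 0$. It satisfies (ii) as well, since each extension of $N$ by $Y \in \Y$ is the pushout along some map $K \to Y$, and this map factors through $B$.
\end{proof}

\begin{lem} \label{lem:transfer}
Suppose that there is a gap over $R$. Then there is a gap over the ring $S$ in each of the following cases:
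\begin{enumerate}
\item $R = eSe$ for an idempotent $e$ such that $Se$ is a projective $R$-module;
\item there is a homomorphism $S \to R$ for which the restriction functor is fully faithful and has essential image closed under extensions.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), put $\Theta = -\otimes_S Se$, $\Phi = \Hom_R(Se,-)$ and $\Psi = -\otimes_R eS$. Note that $\Theta$ is then exact and preserves projectives. In case (2), put $\Theta = -\otimes_S R$ and let $\Phi = \Psi$ be the restriction functor. In both cases $\Phi$ is an exact right adjoint of $\Theta$, we may identify $\Theta\Psi$ with the identity, and $\Ext^1_S(\Psi M,\Phi B) \cong \Ext^1_R(M,B)$.

Let $(\X,\Y,N)$ be a gap. If $(\Psi\X,\Phi\Y,\Psi N)$ is not one, then some $\pi\colon X \to \Psi N$ satisfies (i) and (ii). Given $g\colon M \to N$ with $M \in \X$, the map $\Psi g$ factors through $\pi$, so $g$ factors through $\Theta\pi$. Given an epimorphism $r\colon Z \to N$ with kernel in $\Y$, pull $\Phi r$ back along the unit $\eta\colon \Psi N \to \Phi\Theta\Psi N = \Phi N$. By (ii), $\eta\pi$ factors through $\Phi r$, and by adjunction $\Theta\pi$ factors through $r$. Thus $\Theta\pi$ satisfies (i) and (ii), a contradiction.
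\end{proof}

From now on, $k$ is a field with $\card{k} \ge 2^{\aleph_0}$, unadorned tensor products are over $k$, and $F$ is the free $k$-algebra on $\card{k}$ generators. An $F$-module is just a vector space with a family of linear operators. The last step of the next proof is a construction of Neeman, Ranicki and Schofield~\cite{NRS}.

\begin{lem} \label{lem:algebra}
There is a finite dimensional $k$-algebra $A$ of global dimension at most two such that a gap over $F^{\otimes 4}$ gives rise to a gap over $A$.
\end{lem}

\begin{proof}
Let $Q$ be the quiver with vertices $1,2$, arrows $y\colon 1 \to 2$ and $z\colon 2 \to 1$, and a loop $x$ at $2$. We compose paths from left to right. Let $H$ be obtained from $kQ$ by inverting all non-zero polynomials in $x$ at the vertex $2$, and let $e$ be the idempotent of the vertex $1$. Then $eHe$ is the tensor algebra of the vector space $y\,k(x)\,z$. As $\dim_k k(x) = \card{k}$, we have $eHe \cong F$. Moreover, $He \cong eHe \oplus (k(x)z \otimes eHe)$ is free over $eHe$. Hence Lemma~\ref{lem:transfer}(1) carries a gap from $F^{\otimes 4}$ to $H^{\otimes 4}$.

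Put $S = (kQ)^{\otimes 4}$. The $H^{\otimes 4}$-modules form the full subcategory of those $S$-modules on which, for each of the four factors, the non-zero polynomials in $x$ act bijectively at the vertex $2$. This subcategory is closed under extensions by the five lemma, so Lemma~\ref{lem:transfer}(2) carries the gap to $S$, and Morita equivalence carries it to $M_3(S)$.

The algebra $S$ has a presentation with finitely many generators and with relations of degree at most two. Let $L \subseteq S$ be spanned by $1$ and the generators, let $L^2$ be spanned by the products of two elements of $L$, and put
$$ A = \begin{pmatrix} k & L & L^2 \\ 0 & k & L \\ 0 & 0 & k \end{pmatrix} \subseteq M_3(S). $$
The quiver of $A$ has three vertices and no oriented cycles, so the global dimension is at most two. An $A$-module consists of spaces $M_1,M_2,M_3$ and operators $v_{ij}\colon M_i \to M_j$ for $i<j$, depending linearly on the matrix entry $v$, such that $v_{12}v'_{23} = (vv')_{13}$. Suppose that $1_{12}$ and $1_{23}$ are bijective, and use them to identify the three spaces. Then $v_{12} = v_{13} = v_{23}$ for $v \in L$, and these operators satisfy the defining relations of $S$. Thus restriction identifies $\Mod{M_3(S)}$ with the full subcategory of $\Mod{A}$ on which $1_{12}$ and $1_{23}$ are bijective, and Lemma~\ref{lem:transfer}(2) applies again.
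\end{proof}

We turn to the modules built on trees. Single out distinct generators $f$ and $e_i$, $i<\omega_1$, of $F$, and let $\theta$ stand for $\omega$ or $\omega_1$. We call an $F$-module
\begin{itemize}
\item \emph{$\omega$-separated} if no non-zero element is killed by all $e_n$, $n<\omega$;
\item \emph{$\omega_1$-separated} if no non-zero element is killed by uncountably many $e_i$;
\item \emph{strictly $\theta$-separated} if the kernels of the $e_i$, $i<\theta$, form a decreasing chain with zero intersection.
\end{itemize}
A strictly $\theta$-separated module is $\theta$-separated, and all these properties pass to direct sums.

Let $\lambda > \card{k}$ be a strong limit cardinal of cofinality $\theta$, so that $\lambda^{<\theta} = \lambda$ and $\lambda^\theta = 2^\lambda$; see~\cite[Chapter 5]{Jech}. The \emph{tree module} $T = T_\theta(\lambda)$ is the space of all functions $t\colon \theta \to k^{(\lambda)}$. For $i<\theta$, the function $te_i$ agrees with $t$ below $i$ and vanishes elsewhere. The other generators act as zero. Then $T$ is strictly $\theta$-separated, and its submodule $P$ of functions with bounded support satisfies
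$$ \card{P} = \lambda, \qquad \card{T} = \dim T/P = 2^\lambda. \eqno{(*)} $$
The inclusion $P \subseteq T$ is our version of the sequence $(\dag)$ in~\cite{BS}. We first combine $(*)$ with a diagonalization of the kind used for realizing endomorphism algebras; cf.~\cite{GT}.

\begin{lem} \label{lem:rigid}
Let $T = T_\theta(\lambda)$ and let $D$ be an $F$-module with $\card{D} \le \lambda$. One can change the action of $f$ on the second summand of $D \oplus T$, allowing values in the whole sum, so that the resulting module $C \supseteq D$ satisfies $\Hom_F(C,B) = 0$ for every $\theta$-separated $B$ with $\card{B} \le \lambda$.
\end{lem}

\begin{proof}
Call a subspace $K \subseteq T$ \emph{closed} if
$$ K = \{t \in T \mid te_i \in K \cap P \textrm{ for all } i<\theta\}. $$
By $(*)$, there are at most $2^\lambda$ closed subspaces. Hence there are $2^\lambda$ pairs $(K,c)$ in which $K$ is closed of dimension $2^\lambda$ and $c \in D \oplus T$. By recursion of length $2^\lambda$, choose linearly independent elements $t_{K,c} \in K$, and define $f$ on $T$ so that $t_{K,c}f = c$ for all pairs.

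Let $\varphi\colon C \to B$ be a homomorphism. The subspace $K = T \cap \Ker\varphi$ is closed because $B$ is $\theta$-separated, and it has dimension $2^\lambda$ because $\card{B} \le \lambda$. Therefore $\varphi(c) = \varphi(t_{K,c})f = 0$ for every $c \in C$.
\end{proof}

To make $\Ext^1$ vanish too, we will tensor two such modules. Let $\Lambda = F' \otimes F''$, where $F'$ and $F''$ are copies of $F$, and write $a_n = e_n \otimes 1$ and $b_i = 1 \otimes e_i$. Each $\Lambda$-module $M$ comes with an $F''$-linear map
$$ \delta\colon M \la M^\omega, \qquad z \longmapsto (za_n)_{n<\omega}. $$

\begin{defn} \label{def:good}
A $\Lambda$-module $M$ is \emph{good} if $\delta$ is injective and both $M$ and $\Coker\delta$ are $\omega_1$-separated over $F''$. Given a cardinal $\mu$, a $\Lambda$-module $C$ is \emph{$\mu$-invisible} if $\Hom_\Lambda(C,B) = 0 = \Ext^1_\Lambda(C,B)$ for all good $B$ with $\card{B} \le \mu$.
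\end{defn}

By Proposition~\ref{prop:ET}(1), a module filtered by $\mu$-invisible modules is $\mu$-invisible. The next lemma is the reason for using trees of two different heights.

\begin{lem} \label{lem:good}
The following $\Lambda$-modules are good:
\begin{enumerate}
\item every module $Z$ filtered by good modules, and in particular every direct sum of good modules;
\item $M' \otimes M''$, if $M'$ is $\omega$-separated and $M''$ is strictly $\omega_1$-separated.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Considering the class of an element $z \ne 0$ in the factor where it first appears, we see that for all $z \in Z$
$$ \rho(z) = \max_{n<\omega} \rho(za_n), \qquad \rho(zb_i) = \rho(z) \textrm{ for all but countably many } i. $$
So $\delta$ is injective and $Z$ is $\omega_1$-separated over $F''$. Now let $x = (x_n) \in Z^\omega$, and suppose that $xb_i = \delta(y_i)$ for all $i$ in an uncountable set $I$. We have to show that $x \in \delta(Z)$.

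There is $i \in I$ such that $\rho(x_n) = \rho(x_nb_i) = \rho(y_ia_n)$ for all $n$. Consequently, the ordinals $\rho(x_n)$ have a maximum $\sigma$, and we use induction on $\sigma$. If $\sigma = 0$, then $x = 0$. Otherwise $\sigma$ is a successor, and $\rho(y_j) = \max_n \rho(x_nb_j) \le \sigma$ for every $j \in I$. We can thus read the equations $xb_j = \delta(y_j)$ in the good module $Z_\sigma/Z_{\sigma-1}$, and find $z \in Z_\sigma$ such that all components of $x - \delta(z)$ lie in $Z_{\sigma-1}$. Since $(x-\delta(z))b_j = \delta(y_j - zb_j)$ for $j \in I$, the inductive hypothesis applies to $x - \delta(z)$.

(2) The module is a direct sum of copies of $M'$ over $F'$, and of $M''$ over $F''$, so only the condition on $\Coker\delta$ needs a proof. Let $x$, $I$ and $y_i$ be as above. All $x_n$ lie in $M' \otimes L$ for a subspace $L \subseteq M''$ of countable dimension. On each finite dimensional subspace of $M''$ the operator $e_i$ is injective for all large $i<\omega_1$, so it is injective on $L$ for some $i \in I$. Take a linear map $r\colon M'' \to M''$ with $r(ve_i) = v$ for $v \in L$. As $1 \otimes r$ commutes with each $a_n$, we get
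$$ x_n = (1\otimes r)(x_nb_i) = (1\otimes r)(y_ia_n) = \big((1\otimes r)(y_i)\big)a_n. \qedhere $$
\end{proof}

\begin{lem} \label{lem:invisible}
Let $\mu \ge \card{k}$. Let $C''$ be a module given by Lemma~\ref{lem:rigid} for $\theta = \omega_1$ and a cardinal $\lambda'' > \mu$, and let $C'$ be one given for $\theta = \omega$ and a cardinal $\lambda' > \card{C''}$. Then $C' \otimes C''$ is $\mu$-invisible.
\end{lem}

\begin{proof}
Let $B$ be good with $\card{B} \le \mu$. The outer terms of the exact sequence of $F''$-modules
$$ 0 \la B \overset{\delta}\la B^\omega \la \Coker\delta \la 0 $$
are $\omega_1$-separated and have cardinality at most $2^\mu < \lambda''$. So they receive no non-zero map from $C''$. Let $H = \Ext^1_{F''}(C'',B)$, which is an $F'$-module through the action on $B$. It follows that the map $H \to H^\omega$ induced by $\delta$ is injective. This map sends $h$ to $(ha_n)_n$, so $H$ is $\omega$-separated. Since $\card{H} \le 2^{\card{C''}} < \lambda'$, we obtain $\Hom_{F'}(C',H) = 0$. Hence all terms with $p+q \le 1$ vanish in the spectral sequence
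$$ \Ext^p_{F'}\big(C',\Ext^q_{F''}(C'',B)\big) \Longrightarrow \Ext^{p+q}_\Lambda(C' \otimes C'',B) $$
of~\cite[XVI.4]{CE}.
\end{proof}

Finally, we need to turn graphs, that is, sets with a binary relation, into modules. Let $\D$ be the set of graphs whose vertex set is a subset of $\omega$. There are $2^{\aleph_0}$ homomorphisms $w$ between members of $\D$, and we label distinct generators of $F$ by them. For a graph $G$, let $U(G)$ be the vector space whose basis consists of all homomorphisms $u\colon D \to G$ with $D \in \D$. We put $uw = u \circ w$ if the codomain of $w$ is $D$, and let all other generators kill $u$. This defines a functor $U$ from graphs to $F$-modules. The functor and the last paragraph of the next proof follow an idea of Prze\'zdziecki~\cite{Prz}. The treatment of filtrations is in the spirit of Chase's lemma~\cite{Ch}.

\begin{lem} \label{lem:graphs}
Let $G,G'$ be graphs and let $Z$ be an $F$-module filtered by submodules of direct sums of copies of $U(G')$. If there is a non-zero map $\varphi\colon U(G) \to Z$, then there is a graph homomorphism $G \to G'$.
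\end{lem}

\begin{proof}
Let $S$ range over the countable induced subgraphs of $G$, and choose isomorphisms $u_S\colon D_S \to S$ with $D_S \in \D$. The elements $u_S$ generate $U(G)$, and $u_S \in u_{S'}F$ for $S \subseteq S'$. So the rank of $z_S = \varphi(u_S)$ is a non-decreasing function of $S$.

Suppose that $S$ is the union of $S_0 \subseteq S_1 \subseteq \cdots$ and that $\sigma = \rho(z_S) > 0$. Some map $Z_\sigma/Z_{\sigma-1} \to U(G')$ sends the class of $z_S$ to a non-zero element. This element is fixed by the generator $\mathrm{id}_{D_S}$, so it is a linear combination of finitely many distinct maps $D_S \to G'$. For large $n$, their restrictions to $u_S^{-1}(S_n)$ are still distinct, and therefore $\rho(z_{S_n}) = \sigma$. This shows that the ranks cannot increase strictly along a countable chain, so they have a maximum $\sigma$. Then $\varphi$ induces a non-zero map to $Z_\sigma/Z_{\sigma-1}$, and we obtain a non-zero map $\psi\colon U(G) \to U(G')$.

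Identifying $D_S$ with $S$, let $H_S$ be the finite set of homomorphisms $S \to G'$ which occur in $\psi(u_S)$ with non-zero coefficient. If $S \subseteq S'$, each member of $H_S$ is the restriction of a member of $H_{S'}$. As a countable union of countable sets is countable, $\card{H_S}$ attains a maximum at some $S_*$, and the maximum is positive. For $S_* \subseteq S \subseteq S'$, restriction is then a bijection $H_{S'} \to H_S$. The unique extensions of a fixed member of $H_{S_*}$ are thus compatible, and their union is a homomorphism $G \to G'$.
\end{proof}

\section{Main result}

The \emph{weak Vop\v{e}nka principle} of Ad\'amek, Rosick\'y and Trnkov\'a~\cite{ART}, or WVP, states that there is no sequence of graphs $(G_\alpha \mid \alpha \in \Ord)$ with exactly one homomorphism $G_\alpha \to G_\beta$ for $\alpha \ge \beta$ and none for $\alpha < \beta$. It implies that each class of modules closed under products and summands is preenveloping; see~\cite{AR,Wil}. Our theorem recovers the principle from the Ext-orthogonal classes over a single algebra. In contrast to~\cite{ES}, no forcing is involved. For example, the theorem gives an incomplete cotorsion pair whenever there are no measurable cardinals, which is the hypothesis under which Zhang~\cite{Zh} recently refuted Enochs' conjecture. In particular it gives one under $V=L$, where all pairs cogenerated by a set over a hereditary ring are complete~\cite{ET2}.

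The cardinality argument at the end of the proof is the one from~\cite{BS}. Such arguments go back to Hunter~\cite{Hun}, and \v{S}aroch~\cite{Sar} used them to rule out flat Mittag-Leffler precovers over all non-perfect rings.

\begin{thm} \label{thm:main}
Let $k$ be a field of cardinality at least $2^{\aleph_0}$ and let $A$ be the finite dimensional $k$-algebra from Lemma~\ref{lem:algebra}. If WVP fails, then there is a cotorsion pair $(\A,\B)$ in $\Mod{A}$ such that:
\begin{enumerate}
\item $\A$ is not precovering;
\item $\B$ is not preenveloping.
\end{enumerate}
In particular, if all cotorsion pairs in $\Mod{A}$ are complete, then WVP holds.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:gap} and~\ref{lem:algebra}, it is enough to find a gap over
$$ R = \Gamma \otimes \Lambda \otimes \Delta, $$
where $\Gamma$ and $\Delta$ are two more copies of $F$. A module over $R$ or over $\Gamma \otimes \Lambda$ will be called good, or $\mu$-invisible, if its restriction to $\Lambda$ is. We write $c_n$ for the generator $e_n$ of $\Delta$, and for an $R$-module $M$ we consider the $\Gamma$-submodule
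$$ M_\infty = \{ x \in M \mid xc_n = 0 \textrm{ for all } n<\omega \}. $$

Let $(G_\beta \mid \beta \in \Ord)$ be a counterexample to WVP, and regard $U_\beta = U(G_\beta)$ as a $\Gamma$-module. Define by recursion
$$ \mu_\beta = \card{k} + \card{G_\beta} + \sup_{\gamma<\beta} 2^{\kappa_\gamma}, $$
where $\kappa_\beta$ is the least fixed point of the beth function above $\mu_\beta$. The strong limit cardinals of cofinality $\omega$ are cofinal in $\kappa_\beta$, and so are those of cofinality $\omega_1$. Note also that $\card{U_\beta} \le 2^{\mu_\beta} < \kappa_\beta$.

Let $\clS_\beta$ be the class of all good $R$-modules $M$ such that $\card{M} \le \kappa_\beta$ and $M_\infty$ embeds over $\Gamma$ into a direct sum of copies of $U_\beta$. Put
$$
\Y_\beta = \{ B \in \clS_\beta^\perp \mid B \textrm{ is good and } \card{B} \le 2^{\kappa_\beta} \}, \qquad
\Y = \bigcup_{\beta} \Y_\beta, \qquad \X = {^\perp\Y}.
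$$
Let $k_0$ and $k_1$ be the one-dimensional $F$-modules on which all generators act as $0$ and as $1$, respectively. The $\Lambda$-module $C_0 = k_1 \otimes k_1$ is good by Lemma~\ref{lem:good}. We will show that $(\X,\Y,N)$ is a gap for
$$ N = U_0 \otimes C_0 \otimes k_0, $$
which we identify with $U_0$ as a $\Gamma$-module. Suppose to the contrary that $\pi\colon X \to N$ satisfies conditions (i) and (ii) of Definition~\ref{def:gap}, and fix $\alpha > 0$ with $\card{X} \le \mu_\alpha$.

Our first task is to construct a suitable module $E \in \X$. We choose increasing chains of $F$-modules $C'_\gamma$ and $C''_\gamma$, $\gamma \le \alpha$, of cardinality less than $\kappa_\gamma$, starting from $C'_0 = C''_0 = k_1$. A subscript $<\gamma$ will denote the union of the earlier terms of a chain, which is zero for $\gamma = 0$. For $\gamma > 0$, the modules $C'_{<\gamma}$ and $C''_{<\gamma}$ have cardinality at most $\mu_\gamma$. We obtain $C''_\gamma \supseteq C''_{<\gamma}$ from Lemma~\ref{lem:rigid} with $\theta = \omega_1$ and $\mu_\gamma < \lambda'' < \kappa_\gamma$. Then we obtain $C'_\gamma \supseteq C'_{<\gamma}$ with $\theta = \omega$ and $\card{C''_\gamma} < \lambda' < \kappa_\gamma$. By Lemma~\ref{lem:invisible},
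$$ C_\gamma = C'_\gamma \otimes C''_\gamma \textrm{ is $\mu_\gamma$-invisible for } 0 < \gamma \le \alpha. $$
As far as the operators $e_i$ are concerned, each step only adds a tree module as a direct summand. So the terms, the unions and the factors of the two chains are strictly $\omega$-separated and strictly $\omega_1$-separated, respectively. Since $C_{<\gamma} = C'_{<\gamma} \otimes C''_{<\gamma}$, the module $C_\gamma/C_{<\gamma}$ has a filtration with the two factors
$$ (C'_\gamma/C'_{<\gamma}) \otimes C''_{<\gamma} \qquad \textrm{and} \qquad C'_\gamma \otimes (C''_\gamma/C''_{<\gamma}). $$
It is therefore good by Lemma~\ref{lem:good}.

For $\beta \le \alpha$, let $p_\beta\colon U_\alpha \to U_\beta$ be induced by the homomorphism $G_\alpha \to G_\beta$. By uniqueness, $p_{\beta'}$ factors through $p_\beta$ for $\beta' \le \beta$. Moreover $p_0 \ne 0$, as it sends basis elements to basis elements. The submodules $I_\gamma = \bigcap_{\beta<\gamma} \Ker p_\beta$, $\gamma \le \alpha$, form a decreasing chain with $I_0 = U_\alpha$ and $I_{\beta+1} = \Ker p_\beta$. Consider the $\Gamma \otimes \Lambda$-module
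$$ W = \sum_{\gamma \le \alpha} I_\gamma \otimes C_\gamma \subseteq U_\alpha \otimes C_\alpha. $$
It contains $U_\alpha \otimes C_0$, but the following lemma says that the modules in $\Y_\beta$ can detect only a quotient of $W$ built from $U_\beta$.

\begin{lem} \label{lem:W}
The module $W$ is good. For each $\beta < \alpha$, the map $p_\beta \otimes 1$ induces an exact sequence of $\Gamma \otimes \Lambda$-modules
$$ 0 \la W'_\beta \la W \la W''_\beta \la 0 $$
in which $W'_\beta$ is $2^{\kappa_\beta}$-invisible and $W''_\beta$ is a good submodule of $U_\beta \otimes C_\beta$.
\end{lem}

\begin{proof}
Choose a vector space complement $D_\gamma$ of $C_{<\gamma}$ in $C_\gamma$. For any decreasing chain of vector spaces $(J_\gamma \mid \gamma \le \alpha)$ we have
$$ \sum_{\gamma \le \alpha} J_\gamma \otimes C_\gamma = \bigoplus_{\gamma \le \alpha} J_\gamma \otimes D_\gamma. $$
The partial sums form a filtration of this $\Lambda$-module with the factors $J_\gamma \otimes (C_\gamma/C_{<\gamma})$, so the module is good. This applies to $W$. It also applies to the image $W''_\beta$, where $J_\gamma = p_\beta(I_\gamma)$. These spaces vanish for $\gamma > \beta$, so $W''_\beta \subseteq U_\beta \otimes C_\beta$.

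For the kernel $W'_\beta$ we have $J_\gamma = I_\gamma \cap I_{\beta+1}$. Hence $W'_\beta$ is filtered by $I_{\beta+1} \otimes C_{\beta+1}$ and the modules $I_\gamma \otimes (C_\gamma/C_{<\gamma})$ with $\gamma > \beta+1$. Each $C_\gamma$ with $\gamma > \beta$ is $2^{\kappa_\beta}$-invisible. If $\gamma > \beta+1$, then $C_{<\gamma}$ is a union of such modules. So for a good $B$ with $\card{B} \le 2^{\kappa_\beta}$, the outer terms of the exact sequence
$$ \Hom_\Lambda(C_{<\gamma},B) \la \Ext^1_\Lambda(C_\gamma/C_{<\gamma},B) \la \Ext^1_\Lambda(C_\gamma,B) $$
vanish, and clearly $\Hom_\Lambda(C_\gamma/C_{<\gamma},B) = 0$. Thus all factors of the filtration are $2^{\kappa_\beta}$-invisible, and so is $W'_\beta$.
\end{proof}

We continue with the proof of the theorem. Take a strong limit cardinal $\lambda$ of cofinality $\omega$ with $\mu_\alpha < \lambda < \kappa_\alpha$, regard $P \subseteq T = T_\omega(\lambda)$ as $\Delta$-modules, and put
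$$ E = W \otimes T. $$
We claim that $\Ext^1_R(E,B) = 0$ for each $\beta$ and each $B \in \Y_\beta$. The module $E$ is good, $E_\infty = 0$ and $\card{E} \le \kappa_\alpha$. So if $\beta \ge \alpha$, then $E \in \clS_\beta$ and the claim holds.

If $\beta < \alpha$, we treat $W'_\beta \otimes T$ and $W''_\beta \otimes T$ separately. The first module is $2^{\kappa_\beta}$-invisible, so any extension of it by $B$ has a $\Lambda$-linear section $s$. For $r \in \Gamma \otimes \Delta$, the map $x \mapsto s(xr) - s(x)r$ is $\Lambda$-linear with values in $B$, and hence zero. Thus $s$ is $R$-linear. For the second module, observe that $P$ and $T/P$ are direct sums of one-dimensional $\Delta$-modules. So $W''_\beta \otimes T$ is filtered by $R$-modules which are isomorphic to $W''_\beta$ over $\Gamma \otimes \Lambda$. They lie in $\clS_\beta$ by Lemma~\ref{lem:W}, and Proposition~\ref{prop:ET}(1) applies. This proves that $E \in \X$.

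Now we count. Lemma~\ref{lem:W} with $\beta = 0$ gives a map $q\colon W \to U_0 \otimes C_0$ extending $p_0 \otimes 1$ on $U_\alpha \otimes C_0$. Every linear form $\ell$ on $T$ which vanishes on $P$ is a $\Delta$-linear map $T \to k_0$. By condition (i), there are $R$-linear maps
$$ g_\ell\colon E \la X \qquad \textrm{with} \qquad \pi g_\ell = q \otimes \ell. $$
By $(*)$, there are $2^{2^\lambda}$ such forms. On the other hand, $U_\alpha \otimes C_0 \otimes P$ has cardinality $\lambda$, so it admits at most $2^\lambda$ maps to $X$. Hence there are $\ell \ne \ell'$ such that $g = g_\ell - g_{\ell'}$ vanishes on $U_\alpha \otimes C_0 \otimes P$. Pick $t \in T$ with $(\ell - \ell')(t) = 1$ and put $h(u) = g(u \otimes 1 \otimes t)$ for $u \in U_\alpha$. As $tc_n \in P$ for all $n$, we have obtained a $\Gamma$-linear map
$$ h\colon U_\alpha \la X_\infty \qquad \textrm{with} \qquad \pi h = p_0 \ne 0. $$

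It remains to see that condition (ii) excludes such a map. Let $\beta = \alpha+1$. The augmentation $\Delta \to k_0$ induces an epimorphism from $M = U_0 \otimes C_0 \otimes \Delta$ onto $N$. Both $M$ and the kernel $K$ are good, being direct sums of copies of $C_0$ over $\Lambda$. Since $\Delta$ is a domain, $M_\infty = 0$, and so $M \in \clS_\beta$. By Proposition~\ref{prop:ET}(2), we can embed $K$ into $B \in \clS_\beta^\perp$ so that $B/K$ is $\clS_\beta$-filtered and $\card{B} \le 2^{\kappa_\beta}$. Lemma~\ref{lem:good}(1) shows that $B$ is good, so $B \in \Y_\beta$. The pushout $Z$ of $M$ and $B$ over $K$ fits into exact sequences
$$ 0 \to B \to Z \to N \to 0 \qquad \textrm{and} \qquad 0 \to M \to Z \to B/K \to 0. $$
By the first sequence and (ii), $\pi$ factors through $Z$. Composing with $h$, we get a non-zero $\Gamma$-linear map $U_\alpha \to Z_\infty$. By the second sequence, $Z$ has a filtration $(Z_\sigma)$ with factors in $\clS_\beta$. The submodules $Z_\sigma \cap Z_\infty$ form a filtration of $Z_\infty$ over $\Gamma$. Its factors embed into the modules $(Z_{\sigma+1}/Z_\sigma)_\infty$, and hence into direct sums of copies of $U_\beta$. Lemma~\ref{lem:graphs} now yields a graph homomorphism $G_\alpha \to G_{\alpha+1}$. This contradiction completes the proof.
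\end{proof}

To see that the lower bound is optimal, we use Wilson's theorem~\cite[\S1]{Wil}. It says that WVP is equivalent to the existence, for each class $\C$, of a \emph{$\C$-strong} cardinal $\kappa$. This means that for every ordinal $\lambda$ there is an elementary embedding $j\colon V \to M$ into a transitive class, with critical point $\kappa$, such that $j(\kappa) > \lambda$, $V_\lambda \subseteq M$ and $j(\C) \cap V_\lambda = \C \cap V_\lambda$. The short argument below adapts the easy half of Wilson's proof to a tower of extensions.

\begin{cor} \label{cor:equiv}
For the algebra $A$ of Theorem~\ref{thm:main}, the following are equivalent:
\begin{enumerate}
\item WVP holds.
\item Every cotorsion pair over every ring is complete.
\item Every cotorsion pair in $\Mod{A}$ is complete.
\item Every class of the form ${^\perp\C}$ in $\Mod{A}$ is precovering.
\item Every class of the form $\C^\perp$ in $\Mod{A}$ is preenveloping.
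\end{enumerate}
\end{cor}

\begin{proof}
Clearly (2) implies (3), and (3) implies (4) and (5). Each of these implies (1) by Theorem~\ref{thm:main}.

Assume (1). Let $(\A,\B)$ be a cotorsion pair over a ring $R$, let $N$ be a module, and choose $\nu$ with $R,N \in V_\nu$. Let $\kappa$ be strong for the class $(\B \times \{0\}) \cup \{(\nu,1)\}$. Then $\kappa$ is $\B$-strong. Also $\kappa > \nu$, because for large $\lambda$ the embedding fixes $\nu$ while $j(\kappa) > \nu$.

Define an inverse system $(X_\sigma \mid \sigma < \kappa)$ by putting $X_0 = N$, taking inverse limits at limit stages, and letting $X_{\sigma+1}$ be the fibre product over $X_\sigma$ of representatives of all extensions of $X_\sigma$ by modules from $\B \cap V_\sigma$. As $\kappa$ is inaccessible, we may keep all $X_\sigma$ in $V_\kappa$. Each map $X_{\sigma+1} \to X_\sigma$ is surjective, and its kernel is a product of modules from $\B$. Let $X$ be the module of threads of the system. Then $X \to N$ is surjective, and its kernel lies in $\B$ by the dual of Proposition~\ref{prop:ET}(1), which is~\cite[Proposition 18]{ET}.

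To prove $X \in \A$, let $r\colon Z \to X$ be an epimorphism with kernel $B \in \B$. Choose a limit ordinal $\lambda > \kappa$ such that these data lie in $V_\lambda$, and a corresponding embedding $j\colon V \to M$. It takes our system to a system $(X'_\sigma \mid \sigma < j(\kappa))$ in $M$ which extends it, so $X'_\kappa = X$. The projection $\pi\colon j(X) \to X$ restricts threads to $\kappa$. Since $j$ fixes $V_\kappa$ pointwise, the map $x \mapsto j(x)$ is an $R$-linear section of $\pi$. Now $B \in j(\B) \cap V_\lambda$, so by elementarity $X'_{\lambda+1} \to X'_\lambda$ factors through the pullback of $r$ along $X'_\lambda \to X$. Thus $\pi$ factors through $r$, and $r$ splits.
\end{proof}

\begin{rem}
The algebra $A$ does not depend on the sequence of graphs. Only the cotorsion pair does, and it is definable from that sequence. The proof of Lemma~\ref{lem:invisible} needs two commuting families of operators, and it gives no lower bound over hereditary rings. In particular, we do not answer~\cite[Question 5.3]{Cox} for abelian groups. Nor do we claim that the higher Ext groups vanish between the two classes in Theorem~\ref{thm:main}.
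\end{rem}

\end{document}
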